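\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Ext}{Ext}

\theoremstyle{plain}
\newtheorem*{theoremone}{Theorem 1}
\newtheorem*{theoremtwo}{Theorem 2}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}

\begin{document}

\title{Injectivity of complex earthquakes}
\author{Claude}
\date{Autonomous unpublished manuscript}
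\maketitle

\noindent{\bf R\'esum\'e}\\
D'apr\`es McMullen \cite{mc}, tout chemin de tremblement de terre se prolonge en une application holomorphe propre d'un disque dans l'espace de Teichm\"uller, et cette application est un isomorphisme lorsque cet espace est de dimension complexe $1$. On montre que, pour une surface ferm\'ee de genre au moins $2$, c'est toujours un plongement. Si l'on fixe la lamination et sa longueur, les tremblements de terre complexes obtenus sont disjoints ou confondus. Pris sur leur domaine complet, ils forment une partition de l'espace de Teichm\"uller d\`es que la lamination est une courbe ou n'a pas de feuille ferm\'ee.\\

\noindent{\bf Abstract}\\
By a theorem of McMullen \cite{mc}, every earthquake path extends to a proper holomorphic map from a disc to Teichm\"uller space, and this map is an isomorphism when that space has complex dimension $1$. We show that for a closed surface of genus at least $2$ it is always an embedding. Once the lamination and its length are fixed, two such complex earthquakes are disjoint or equal. Taken on their full domains, they partition Teichm\"uller space as soon as the lamination is a curve or has no closed leaf.

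\newpage

\section*{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$, let $\T$ be its Teichm\"uller space and let $\lambda$ be a non-zero measured geodesic lamination. A hyperbolic surface $X\in\T$ can be deformed along $\lambda$ in three classical ways. Shearing gives the {\em earthquake} $\tw_{a\lambda}X$, $a\in\R$. Inserting flat strips along the leaves gives the {\em grafted} Riemann surface $\gr_{b\lambda}X$, $b\geq 0$. Finally $X$ can be {\em bent} in $\Hp^3$. Suppose that $X$, bent along $b\lambda$, is a boundary component of the convex core of a quasi-Fuchsian manifold. The component of the conformal boundary which faces it is then $\gr_{b\lambda}X$. The opposite component, with its orientation reversed, is denoted by $\gr_{-b\lambda}X$.

In \cite{mc}, C. McMullen assembled these deformations into a single holomorphic map, the {\em complex earthquake}
$$\eq_{X,\lambda}(a+ib)=\gr_{b\lambda}(\tw_{a\lambda}X).$$
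The right-hand side makes sense on an open set $\hat D(X,\lambda)\subset\C$ which contains the closed upper half-plane. Let $D(X,\lambda)$ be the component of this set containing $\R$. McMullen proved that $D(X,\lambda)$ is simply connected and that $\eq_{X,\lambda}:D(X,\lambda)\to\T$ is proper. For the punctured surfaces whose Teichm\"uller space has complex dimension $1$, he proved that this map is an isomorphism. He deduced that grafting is a homeomorphism for these surfaces, and he obtained bending coordinates on their Bers slices. Related coordinates for punctured torus groups are due to Keen and Series \cite{ks}.

In higher dimension a proper holomorphic disc may have double points and critical points, and to our knowledge it has remained open whether complex earthquakes do. The known results concern lines in the closed upper half-plane. Earthquake paths are embedded (see \cite{ker}). Scannell and Wolf \cite{sw} showed that $\gr_\lambda:\T\to\T$ is a homeomorphism, so that each horizontal line is embedded. Dumas and Wolf \cite{dw} showed that each vertical ray is embedded. When $\lambda$ is a curve, Gupta \cite{gupta} showed that the upper half-plane is asymptotic to a Teichm\"uller disc. None of these results rules out a coincidence between two parameters whose real and imaginary parts both differ, and none of them applies below the real axis, where $\eq_{X,\lambda}$ depends on the whole of a hyperbolic $3$-manifold. Our first result settles the question.

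\begin{theoremone}
For every $X\in\T$ and every $\lambda\neq 0$, the complex earthquake $\eq_{X,\lambda}:D(X,\lambda)\to\T$ is a proper holomorphic embedding. It remains injective and proper on $\hat D(X,\lambda)$.
\end{theoremone}

The surjectivity in McMullen's isomorphism also has a counterpart in every genus. The length $\ell_X(\lambda)$ is constant along an earthquake path. When we fix it, we get a family of complex earthquakes which has the right dimension to fill $\T$.

\begin{theoremtwo}
Let $\lambda\neq 0$ and $l>0$. Any $Y\in\T$ can be written in at most one way as
$$Y=\gr_{s\lambda}X,\qquad s\in\R,\quad \ell_X(\lambda)=l.$$
Such an expression exists with $s\geq 0$ if and only if $\ell_Y(\lambda)\leq l$. If $\lambda$ is a weighted simple closed curve or has no closed leaf, then it exists for every $Y$. In that case the sets $\eq_{X,\lambda}(\hat D(X,\lambda))$ form a partition of $\T$, indexed by the earthquake paths along $\lambda$ on which $\lambda$ has length $l$.
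\end{theoremtwo}

We do not address here whether $\hat D(X,\lambda)$ is always connected.

Both theorems come from a monotonicity property. We fix $Y$, we show that the equation $\gr_{s\lambda}X=Y$ has exactly one solution $X(s)$ for each $s$ in an explicit interval, and we prove that $\ell_{X(s)}(\lambda)$ is strictly increasing. For $s<0$, the first step rests on the local rigidity of cone-manifolds (\cite{hk}, \cite{brom}), applied to a double as in the work of Bonahon and Otal \cite{bo}. It also needs a compactness statement, for which we use Lecuire's technique of slightly bent curves (\cite{plissage}, \cite{continuity}). We pass from multi-curves to arbitrary laminations by the method with which Dular and Schlenker \cite{ds} proved that a convex core is determined by its bending lamination (see also \cite{dular}). For the second step we attach a Hermitian form to a family of complex Lagrangian subspaces, and we show that the purely topological injectivity obtained in the first step forces this form to be positive. For convex cores bent along multi-curves, lengths were shown to be coordinates by Choi and Series \cite{cs}, with different arguments.\\

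Section 1 fixes the notation and collects the results we need on projective structures and on analytic sets. Section 2 contains the compactness statement for convex pleated surfaces. We solve the equation $\gr_{s\lambda}X=Y$ in section 3 and prove the monotonicity in section 4. The two theorems are deduced in section 5.

\section{Definitions}

We set $n=3g-3$ and we use a Bers embedding to get global holomorphic coordinates on $\T$. The space of measured geodesic laminations on $S$ is $\ML$, and $i(\cdot,\cdot)$ is the intersection number. Closed curves are essential, are considered up to free homotopy and need not be simple. We write $\ell_X$ for hyperbolic length on $X$ and $\Ext_X$ for extremal length. If $\rho$ is a representation of $\pi_1(S)$ in $PSL_2(\C)$, then $\ell_\rho(c)$ is the translation length of $\rho(c)$.

Let $\CP$ be the space of marked complex projective structures on $S$; a general reference is \cite{dumas}. The forgetful map $p:\CP\to\T$ is a holomorphic submersion. The holonomy map $\hol$ is a local biholomorphism from $\CP$ to the complex manifold $\CR$ of conjugacy classes of non-elementary representations $\pi_1(S)\to PSL_2(\C)$. The manifold $\CR$ carries Goldman's holomorphic symplectic form, whose restriction to the Fuchsian representations is a non-zero multiple of the Weil--Petersson form \cite{goldman}. The fibres of $p$ are Lagrangian for the pull-back of Goldman's form (\cite{kawai}, \cite{loustau}). By a theorem of Thurston (see \cite{kt}), projective grafting $(\mu,X)\mapsto\Gr_\mu X$ is a homeomorphism from $\ML\times\T$ to $\CP$. We put $\gr_\mu=p\circ\Gr_\mu$.

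For $Z,Y\in\T$, let $Q(Z,Y)$ be the quasi-Fuchsian representation with conformal boundary $Z\sqcup\overline Y$, and let $\beta(Z,Y)\in\CP$ be the projective structure that it induces on $Z$. The map $\beta$ is a homeomorphism from $\T\times\T$ to an open subset of $\CP$, and $Q(Y,Z)$ is the complex conjugate of $Q(Z,Y)$. The equality $\Gr_\mu X=\beta(Z,Y)$ holds exactly when the boundary component of the convex core of $Q(Z,Y)$ facing $Z$ has induced metric $X$ and bending lamination $\mu$. Let $\CB_\mu$ be the set of those $X$ for which it holds for some $Z$ and $Y$. For $X\in\CB_\mu$ we define
$$\Gr_{-\mu}X=\beta(Y,Z),\qquad \gr_{-\mu}X=Y.$$
The set $\{(\mu,X)\,|\,X\in\CB_\mu\}$ is open in $\ML\times\T$, it contains $\{0\}\times\T$, and these two maps are continuous on it.

We will use three inequalities. If $X\in\CB_\mu$, $Y=\gr_{-\mu}X$ and $\rho=\hol(\Gr_\mu X)$, then
\begin{align}
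\ell_\rho(c)&\leq 2\,\ell_Y(c)\quad\mbox{for every closed curve }c,\label{eqbers}\\
\ell_X(\mu)&\leq K,\label{eqbridge}
\end{align}
where $K$ depends only on $S$. These are due to Bers \cite{bers} and to Bridgeman \cite{bridgeman} respectively. If instead $X$ is arbitrary and $Y=\gr_\mu X$, then
\begin{equation}\label{eqext}
\Ext_Y(\mu)\leq\ell_X(\mu).
\end{equation}
For a weighted curve this follows from the modulus of the grafted cylinder, and the general case follows by continuity (see \cite{tanigawa}).\\

Now fix $\lambda\neq0$. Let $w$ be the largest weight of a closed leaf of $\lambda$, and put $I_\lambda=(-\pi/w,+\infty)$. When $\lambda$ has no closed leaf we put $I_\lambda=\R$. The two sets
\begin{align*}
\CU_\lambda&=\{(X,s)\in\T\times\R\;|\;s\geq0\mbox{ or }X\in\CB_{|s|\lambda}\},\\
\CD_\lambda&=\{(X,a+ib)\in\T\times\C\;|\;(\tw_{a\lambda}X,b)\in\CU_\lambda\}
\end{align*}
are open, and $\hat D(X,\lambda)=\{t\,|\,(X,t)\in\CD_\lambda\}$. On $\CD_\lambda$ we write $E(X,t)=E_t(X)=\eq_{X,\lambda}(t)$.

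Choose a maximal geodesic lamination containing the support of $\lambda$ and let $V\cong\R^{2n}$ be its space of real transverse cocycles. Bonahon's shear-bend coordinates \cite{shear} have the following properties.
\begin{description}
\item - They identify $\T$, real analytically, with an open cone in $V$. There is a local biholomorphism $z\mapsto\rho_z$ from $\T+iV\subset V_\C$ to the character variety which sends $X\in\T$ to its Fuchsian representation.
\item - There is a non-zero $v\in V$ such that $\tw_{a\lambda}X=X+av$, and such that $\rho_{X+ibv}$ is the holonomy of $\Gr_{b\lambda}X$ for $b\geq0$. Up to sign, $v$ is the cocycle of $\lambda$; the second condition fixes the sign, hence the direction of our earthquakes.
\item - The Weil--Petersson K\"ahler form is a constant form $\omega$ on $V$ (see \cite{sb}), and there is a constant $\kappa\neq0$ such that
\begin{equation}\label{eqlength}
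\ell_X(\lambda)=\kappa\,\omega(v,X).
\end{equation}
\end{description}
We extend $\omega$ to a complex bilinear form on $V_\C$.

\begin{lemma}\label{local}
Let $(X_0,t_0)\in\CD_\lambda$. There is a holomorphic submersion $G$ from a neighbourhood of $X_0+t_0v$ in $V_\C$ to $\T$, whose fibres are Lagrangian for $\omega$, such that $E(X,t)=G(X+tv)$ near $(X_0,t_0)$. In particular $E$ is real analytic, and it is holomorphic in $t$.
\end{lemma}

\begin{proof}
By Schwarz reflection, $\rho_{\bar z}$ is the complex conjugate of $\rho_z$. Hence the continuous map $(X,a+ib)\mapsto\Gr_{b\lambda}(\tw_{a\lambda}X)$ has holonomy $\rho_{X+(a+ib)v}$ on all of $\CD_\lambda$. We take $G(z)=p\circ\hol^{-1}(\rho_z)$, with the appropriate local inverse of $\hol$.

Every $\rho_z$ with $z\in\T+\C v$ is non-elementary, because it or its complex conjugate is the holonomy of a projective structure. So Goldman's form pulls back to a holomorphic form on a connected neighbourhood of $\T+\C v$. Its coefficients are constant on the real open set $\T$, hence everywhere, and it is a non-zero multiple of $\omega$. Since the fibres of $p$ are Lagrangian, so are those of $G$.
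\end{proof}

By an {\em analytic set} we mean the common zero set of finitely many real analytic functions on an open subset of some $\R^m$. Such a set has a locally finite triangulation \cite{loj}. If it has dimension $d\geq1$, then every $(d-1)$-simplex is a face of an even number of $d$-simplices (\cite{bh}, \cite{sullivan}). We will need two consequences of this fact.

\begin{claim}\label{analytic}
A compact contractible analytic set is a point. An analytic set which is homeomorphic to a proper closed subset of an open interval is discrete.
\end{claim}

\begin{proof}
In a compact analytic set of dimension $d\geq1$, the sum of the $d$-simplices is a non-zero homology class modulo $2$. This gives the first assertion. For the second one, a component which is not a point would be an interval with an endpoint, and this endpoint would be a vertex of exactly one edge.
\end{proof}

\section{Convex pleated surfaces}

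Let $X\in\CB_\mu$, $Y=\gr_{-\mu}X$ and $\rho=\hol(\Gr_\mu X)$. We denote by $f:\Hp^2\to\Hp^3$ the $\rho$-equivariant pleated map from the universal cover of $X$ to the corresponding boundary component of the convex hull of the limit set. The {\em bending} of a geodesic segment of $\Hp^2$ is its transverse measure for the lift of $\mu$. We start with the closed leaves of $\mu$.

\begin{lemma}\label{wedge}
If $\gamma$ is a closed leaf of $\mu$ with weight $\theta$, then $\theta<\pi$ and $\ell_X(\gamma)\leq(1-\theta/\pi)\,\ell_Y(\gamma)$.
\end{lemma}

\begin{proof}
The isometry $\rho(\gamma)$ preserves the two flat pieces adjacent to its axis, so we may assume that it is $z\mapsto e^{\ell_X(\gamma)}z$. The planes of these two pieces cut off two round discs. Both lie in the component of the domain of discontinuity facing $f(\Hp^2)$, and together they cover a sector of angle $\pi+\theta$. The other component $\Omega$ therefore lies in a sector of angle $\pi-\theta$, and $\theta<\pi$. The annulus $\Omega/\langle\rho(\gamma)\rangle$ has modulus $\pi/\ell_Y(\gamma)$. It is essentially embedded in the quotient of that sector, whose modulus is $(\pi-\theta)/\ell_X(\gamma)$.
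\end{proof}

In particular $\CU_\lambda\subset\T\times I_\lambda$. The next two lemmas are versions of the slight bending lemmas of \cite{plissage} and \cite{continuity}. We need them for any amount of bending below $\pi$, and we include the proofs.

\begin{lemma}\label{chord}
If a geodesic segment $[x,y]\subset\Hp^2$ has bending at most $\theta<\pi$, then $d(f(x),f(y))\geq\cos(\theta/2)\,d(x,y)$.
\end{lemma}

\begin{proof}
Approximating the bending measure by finite ones as in \cite{em}, we see that $f|_{[x,y]}$ is a uniform limit of piecewise geodesic paths of the same length whose exterior angles have sum at most $\theta$. It is enough to treat such a path. Choose a point $q$ on it such that the angles strictly before $q$ have sum $A\leq\theta/2$ and those strictly after $q$ have sum $B\leq\theta/2$. The angle at $q$ is at most $\theta-A-B$. So there is a unit vector $u$ at $q$ which makes an angle at most $\theta/2-A$ with the incoming velocity and an angle at most $\theta/2-B$ with the outgoing one.

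Let $r$ be the signed distance to the plane through $q$ orthogonal to $u$. It is convex on $\{r\geq0\}$, so in this half-space the angle between $\nabla r$ and the velocity of a geodesic does not increase. After $q$, this angle can thus increase only at the vertices, and by at most $B$ in total. It stays at most $\theta/2$, and $r$ grows at speed at least $\cos(\theta/2)$. The same holds before $q$ by symmetry. We conclude because $r$ is $1$-Lipschitz.
\end{proof}

\begin{lemma}\label{closed}
For every $\theta<\pi$ there are constants $R(\theta)$ and $C(\theta)$ with the following property. Let $c$ be a closed curve. If every segment of length at most $R(\theta)$ of the axis of $c$ has bending at most $\theta$, then $\ell_X(c)\leq C(\theta)\,\ell_Y(c)$.
\end{lemma}

\begin{proof}
By Lemma \ref{chord}, the restriction of $f$ to each such segment is bi-Lipschitz with constant $1/\cos(\theta/2)$. If $R(\theta)$ is large enough, the local-to-global principle \cite[Chapter 3]{cdp} shows that $f$ maps the whole axis to a quasi-geodesic, with constants depending only on $\theta$. Hence $\ell_X(c)$ is bounded by a multiple of $\ell_\rho(c)$, and we apply (\ref{eqbers}).
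\end{proof}

We can now prove the compactness statement. In the last part of its proof, the idea of crossing a leaf of weight less than $\pi$ by a curve which is otherwise long and almost unbent is taken from \cite[\S4]{continuity}.

\begin{prop}\label{compact}
Let $\Gamma=\gamma_1\cup\dots\cup\gamma_r$ be a multi-curve, possibly empty. Consider laminations $\mu_k=\sum_j\theta_{j,k}\gamma_j+\nu_k$, where the support of $\nu_k$ is disjoint from $\Gamma$. Assume that $\theta_{j,k}\to\theta_j\in[0,\pi)$ and that $\nu_k\to\nu$, where $\nu$ has no closed leaf and may be zero. Put $\mu=\sum_j\theta_j\gamma_j+\nu$. If $X_k\in\CB_{\mu_k}$ and if $Y_k=\gr_{-\mu_k}X_k$ converges to $Y\in\T$, then a subsequence of $(X_k)$ converges to some $X\in\CB_\mu$ with $\gr_{-\mu}X=Y$.
\end{prop}

\begin{proof}
We have $\Gr_{\mu_k}X_k=\beta(\gr_{\mu_k}X_k,Y_k)$. If a subsequence of $(X_k)$ converges to $X\in\T$, then $\Gr_\mu X=\beta(\gr_\mu X,Y)$ by continuity, which is the conclusion. So let us assume that $(X_k)$ leaves every compact set. After extracting a subsequence, it converges in Thurston's compactification: there are $\eps_k\to0$ and $\xi\in\ML-\{0\}$ such that $\eps_k\ell_{X_k}$ tends to $i(\xi,\cdot)$, on each closed curve and uniformly on compact subsets of $\ML$ (see \cite{currents}).

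Call a closed curve $c$ {\em bounded} if $\ell_{X_k}(c)$ is bounded. A bounded curve satisfies $i(c,\xi)=0$. We will get a contradiction by finding a bounded curve which crosses $\xi$.

\begin{claim}\label{small}
Every closed curve $c$ with $i(c,\mu)<\pi$ is bounded.
\end{claim}

\begin{proof}
There is $\theta<\pi$ such that $i(c,\mu_k)\leq\theta$ for large $k$. If $\ell_{X_k}(c)>R(\theta)$, a segment of the axis of length at most $R(\theta)$ is shorter than a period, so its bending is at most $\theta$. Lemma \ref{closed} then gives $\ell_{X_k}(c)\leq C(\theta)\ell_{Y_k}(c)$.
\end{proof}

In particular $i(\gamma_j,\xi)=0$ for all $j$. By (\ref{eqbridge}) we also have $i(\mu,\xi)=\lim\eps_k\ell_{X_k}(\mu_k)=0$.

To construct more bounded curves, fix an auxiliary hyperbolic metric on $S$. Let $L$ be a minimal geodesic lamination which is not a closed geodesic and which crosses neither $\Gamma$ nor $\nu$. Let $x$ be a point of its lift to $\Hp^2$. The unit vectors tangent to $L$ are recurrent under the geodesic flow. So there are $d_m\in\pi_1(S)$ such that $d_mx$ is reached from $x$ by following the leaf for a time tending to $\infty$ and then an arc of length tending to $0$, the directions being asymptotically the same. We call the $d_m$ the {\em returns} of $L$ at $x$. Their closed geodesics follow these long leaf segments more and more closely, and they have the following properties.
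\begin{description}
\item - The $\mu$-measure of the short arc tends to $0$, since $L$ is disjoint from $\Gamma$ and $\nu$ has no atom. Hence $i(d_m,\mu)\to0$, and $d_m$ is bounded for large $m$.
\item - For large $m$, $d_m$ crosses $L$. Indeed the closed geodesics disjoint from $L$ stay at a definite distance from $L$.
\item - If a closed geodesic crosses $L$, then it crosses $d_m$ for large $m$, since every half-leaf is dense in $L$.
\end{description}
By the first two properties, no component of $\xi$ can have such an $L$ as its support. Hence $\xi$ is a weighted multi-curve. Let $\delta$ be one of its components. It is disjoint from $\nu$, and it is either a component of $\Gamma$ or disjoint from $\Gamma$. If $\delta=\gamma_j$ we put $\vartheta_k=\theta_{j,k}$, and otherwise we put $\vartheta_k=0$. Choose $\theta<\pi$ and $\eta>0$ such that $\lim\vartheta_k+2\eta<\theta$.

Fix a lift $\tilde\delta$ of $\delta$. Let $F_1$ and $F_2$ be the two components adjacent to $\tilde\delta$ of the complement of the lift of $\Gamma\cup\delta$. For $h\in\pi_1(S)$, let $m(h)$ be the $\nu$-measure of the set of leaves which separate $\tilde\delta$ from $h\tilde\delta$. We have $m(hh')\leq m(h)+m(h')$.

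\begin{claim}\label{long}
For $e=1,2$, there is $h_e$ in the stabiliser of $F_e$ such that $m(h_e)<\eta$ and such that, for every $k$, the geodesics $\tilde\delta$ and $h_e\tilde\delta$ are at distance more than $R(\theta)$ in the universal cover of $X_k$.
\end{claim}

\begin{proof}
We first find a bounded curve $c_0$ and elements $d$ of the stabiliser of $F_e$, with axes in the interior of $F_e$, which cross $c_0$ and for which $m(d)$ is as small as we wish. If $F_e$ misses the lift of $\nu$, we take for $c_0=d$ a self-intersecting closed geodesic in the projection of $F_e$; then $m(d)=0$. Otherwise we follow a path in $F_e$ from $\tilde\delta$ up to the first point $x$ where it meets the lift of the support of $\nu$, and we consider the returns $d_m$ at $x$ of the corresponding component of $\nu$. This path, the leaf segment, the short arc and the image of the path under $d_m$ join $\tilde\delta$ to $d_m\tilde\delta$. So $m(d_m)\to0$. We take for $c_0$ one bounded return which crosses that component, and for $d$ any sufficiently late return.

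By the collar lemma there is $l_0>0$ such that every closed curve which crosses $c_0$ has length at least $l_0$ on every $X_k$. Choose $N$ with $(N-1)l_0>R(\theta)$, then choose $d$ with $m(d)<\eta/N$, and put $h_e=d^N$. We have $m(h_e)<\eta$. In the universal cover of $X_k$, the geodesics $\tilde\delta$ and $d\tilde\delta$ are disjoint and lie on the same side of the axis of $d$. So the orthogonal projection of $\tilde\delta$ to this axis has length at most $\ell_{X_k}(d)$. The projections of $\tilde\delta$ and $d^N\tilde\delta$ are therefore at distance at least $(N-1)\ell_{X_k}(d)>R(\theta)$, and so are the geodesics themselves.
\end{proof}

Put $c=h_1h_2$. The geodesics
$$\dots,\ h_2^{-1}\tilde\delta,\ \tilde\delta,\ h_1\tilde\delta,\ c\tilde\delta,\ ch_1\tilde\delta,\ \dots$$
form a reduced edge path in the tree dual to $\Gamma\cup\delta$, and $c$ translates this path by two edges. In any hyperbolic metric, they are therefore exactly the lifts of $\Gamma\cup\delta$ crossed by the axis of $c$. Thus $i(c,\xi)>0$ and $i(c,\nu)=m(h_1)+m(h_2)<2\eta$. By Claim \ref{long}, a segment of this axis of $X_k$-length at most $R(\theta)$ meets at most one of these geodesics and is shorter than a period. Its bending is at most $\vartheta_k+i(c,\nu_k)$, which is less than $\theta$ for large $k$. By Lemma \ref{closed} the curve $c$ is bounded, and we have our contradiction.
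\end{proof}

\section{Grafting with a real parameter}

In this section we solve the equation $\gr_{s\lambda}X=Y$. We rely on the following two results.

\begin{prop}[Scannell--Wolf \cite{sw}]\label{scannell}
For every $\mu\in\ML$, the map $\gr_\mu:\T\to\T$ is a homeomorphism.
\end{prop}

\begin{prop}[Bromberg \cite{brom}, extending Hodgson--Kerckhoff \cite{hk}]\label{cone}
Let $N$ be a geometrically finite hyperbolic cone $3$-manifold without cusps, whose singular locus is a link and whose cone angles are at most $2\pi$. Then the marked cone structures near $N$ are parametrised by their cone angles and their conformal boundary. In particular two of them with the same angles and the same conformal boundary have conjugate holonomies.
\end{prop}

Here a structure is near $N$ when its holonomy, which is defined on the fundamental group of the complement of the link, is near that of $N$.

\begin{prop}\label{homeo}
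For every $\lambda\neq0$, the map
$$\Psi:\CU_\lambda\to\T\times I_\lambda,\qquad\Psi(X,s)=(\gr_{s\lambda}X,s),$$
is a homeomorphism.
\end{prop}

\begin{proof}
By invariance of domain it suffices to show that $\Psi$ is bijective. Over $s\geq0$ this is Proposition \ref{scannell}. It remains to prove that $\gr_{-\mu}:\CB_\mu\to\T$ is bijective whenever all the closed leaves of $\mu$ have weight less than $\pi$.

\begin{claim}\label{rational}
Proposition \ref{homeo} holds when $\lambda$ is a weighted multi-curve.
\end{claim}

\begin{proof}
Let $(X,s)\in\CU_\lambda$ with $s<0$, and put $Y=\gr_{s\lambda}X$. Take the quasi-Fuchsian manifold with holonomy $\hol(\Gr_{|s|\lambda}X)$, remove the end bounded by the convex pleated surface $X$, and double what remains along $X$. We get a geometrically finite cone-manifold without cusps. Its conformal boundary is $Y\sqcup\overline Y$, its singular locus is the support of $\lambda$, and a leaf of $|s|\lambda$ with weight $\theta$ has cone angle $2(\pi-\theta)$. Its holonomy is obtained from the quasi-Fuchsian one and from the reflections in the planes of the flat pieces of $X$, so it varies continuously with $(X,s)$. This holonomy determines the quasi-Fuchsian representation, hence $X$. By Proposition \ref{cone}, $\Psi$ is injective near $(X,s)$, and so it is a local homeomorphism there.

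At a point $(X,0)$, the map $\Psi$ is a local diffeomorphism, since it is smooth by Lemma \ref{local} and is the identity on $\T\times\{0\}$. By Proposition \ref{compact} with $\nu_k=0$, the map $\Psi$ is proper over $\T\times(I_\lambda\cap(-\infty,0])$. It is therefore a finite covering of this connected set. The point $(Y,0)$ has exactly one preimage, so this covering has one sheet.
\end{proof}

For the general case we follow the method of \cite{ds}. Write $\mu=\sum_j\theta_j\gamma_j+\nu$, where $\theta_j<\pi$ and $\nu$ has no closed leaf. Approximate $\nu$ by multi-curves $\nu_k$ which are disjoint from the $\gamma_j$ and have weights less than $\pi$, and put $\mu_k=\sum_j\theta_j\gamma_j+\nu_k$. By Claim \ref{rational}, each $g_k=\gr_{-\mu_k}$ is a homeomorphism from $\CB_{\mu_k}$ to $\T$.

Let $Y\in\T$ and let $A\subset\CB_\mu$ be the fibre of $\gr_{-\mu}$ over $Y$. By Lemma \ref{local} it is an analytic set. Proposition \ref{compact} shows that it is compact, by taking the constant sequence $\mu$, and that it is not empty, by taking $X_k=g_k^{-1}(Y)$.

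\begin{claim}\label{contractible}
The set $A$ is contractible.
\end{claim}

\begin{proof}
Being a finite polyhedron, $A$ is a retract of an open neighbourhood $W\subset\T$. There is an open ball $B$ around $Y$ such that $g_k^{-1}(B)\subset W$ for all large $k$. Otherwise we could find, along a subsequence, points $X_k\notin W$ with $g_k(X_k)\to Y$, and by Proposition \ref{compact} they would accumulate on $A$. On the other hand, since $A$ is compact, we have $A\subset\CB_{\mu_k}$ and $g_k(A)\subset B$ for large $k$. The inclusion of $A$ in $W$ thus factors through the contractible set $g_k^{-1}(B)$. Composing with the retraction, we see that the identity of $A$ is homotopic to a constant.
\end{proof}

By Claim \ref{analytic}, $A$ is a single point. This proves Proposition \ref{homeo}.
\end{proof}

\section{The monotonicity of length}

We fix $\lambda\neq0$. By Proposition \ref{homeo}, the real analytic map
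$$\Phi:\CD_\lambda\to\T\times(\R+iI_\lambda),\qquad\Phi(X,t)=(E(X,t),t),$$
is a homeomorphism. In particular $\CD_\lambda$ is connected. The Jacobian determinant $\Delta(X,t)$ of $\Phi$ is that of $E_t$ at $X$, and the kernel of $d\Phi$ is that of $dE_t$. Since $E_0$ is the identity, the analytic set $\Sigma=\{\Delta=0\}$ misses $\T\times\{0\}$ and is nowhere dense. Since $\Phi$ is a homeomorphism, $\Delta$ does not change sign.

For $(X,t)\in\CD_\lambda$, let $\Lambda(X,t)\subset V_\C$ be the kernel of the complex linear extension of $d_XE_t$. In the notation of Lemma \ref{local}, it is the kernel of $dG$ at $X+tv$. So it is a Lagrangian subspace, which depends real analytically on $(X,t)$ and holomorphically on $t$. Consider the Hermitian form $H(\alpha,\alpha')=i\,\omega(\alpha,\overline{\alpha'})$ on $V_\C$. For $u,u'\in V$ we have
\begin{equation}\label{eqherm}
H(u+iu',u+iu')=2\,\omega(u,u').
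\end{equation}
Since $\overline\Lambda$ is Lagrangian, the kernel of $H|_\Lambda$ is
\begin{equation}\label{eqkernel}
\Lambda\cap\overline\Lambda=(\ker d_XE_t)\otimes\C.
\end{equation}

\begin{lemma}\label{positive}
The form $H$ is positive definite on $\Lambda(X,t)$ when $(X,t)\notin\Sigma$. It is positive semi-definite on $\Lambda(X,t)$ for all $(X,t)\in\CD_\lambda$.
\end{lemma}

\begin{proof}
If $J$ denotes the complex structure of $\T$ at $X$, then $\Lambda(X,0)=\{u+iJu\,|\,u\in V\}$. By (\ref{eqherm}), $H$ is positive definite on this space, because $\omega$ is a K\"ahler form. We have to show that the signature does not change across $\Sigma$.

Let $\varphi_1,\dots,\varphi_n:V_\C\to\C$ be the components of the extension of $d_XE_t$ in our holomorphic coordinates. Define $\alpha_j\in V_\C$ by $\omega(\alpha_j,\cdot)=\varphi_j$. The $\alpha_j$ form a basis of the $\omega$-orthogonal of $\Lambda$, which is $\Lambda$. Let $M(X,t)$ be the matrix of $H$ in this basis.

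\begin{claim}\label{det}
The determinant of $M$ is a constant non-zero multiple of $\Delta$.
\end{claim}

\begin{proof}
We compute $\omega^n(\alpha_1,\dots,\alpha_n,\overline\alpha_1,\dots,\overline\alpha_n)$ in two ways, up to non-zero constant factors. It is the Pfaffian of the matrix of $\omega$ on these $2n$ vectors. The two diagonal blocks of this matrix vanish, so we get $\det M$. It is also the determinant of the $2n$ vectors, hence that of the forms $\varphi_j,\overline\varphi_j$, and this is $\Delta$.
\end{proof}

Let $\Sigma_2\subset\Sigma$ be the analytic set where the kernel of $d\Phi$ has dimension at least $2$.

\begin{claim}\label{codim}
The set $\Sigma_2$ has codimension at least $2$ in $\CD_\lambda$.
\end{claim}

\begin{proof}
Otherwise it contains a smooth hypersurface $P$. At every point of $P$, the kernel of $d\Phi$ meets the tangent space of $P$ non-trivially, so $\Phi|_P$ is nowhere an immersion. Applying the constant rank theorem near a point where its rank is maximal, we find that $\Phi|_P$ is not injective. This contradicts Proposition \ref{homeo}.
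\end{proof}

At a point of $\Sigma-\Sigma_2$, exactly one eigenvalue of $M$ vanishes, by (\ref{eqkernel}). On a small neighbourhood $O$ of this point the other $n-1$ eigenvalues keep their signs. By Claim \ref{det}, $\det M$ does not change sign either. So the signature of $M$ is constant on $O-\Sigma$, which is dense in $O$. The signature on $\CD_\lambda-\Sigma$ therefore extends to a locally constant function on $\CD_\lambda-\Sigma_2$. By Claim \ref{codim} this set is connected. Hence $M$ is positive definite on $\CD_\lambda-\Sigma$, and it is positive semi-definite everywhere by continuity.
\end{proof}

For $Y\in\T$ and $s\in I_\lambda$, let $X_Y(s)$ be the unique surface such that $\gr_{s\lambda}X_Y(s)=Y$. It depends continuously on $(Y,s)$.

\begin{prop}\label{monotone}
For every $Y\in\T$, the function $l_Y(s)=\ell_{X_Y(s)}(\lambda)$ is strictly increasing on $I_\lambda$, and it tends to $+\infty$ with $s$. If $\lambda$ is a weighted simple closed curve or has no closed leaf, then $l_Y$ is a homeomorphism from $I_\lambda$ to $(0,+\infty)$.
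\end{prop}

\begin{proof}
The set $\{(X,s)\in\CU_\lambda\,|\,E(X,is)=Y,\ \Delta(X,is)=0\}$ is analytic. It projects homeomorphically to a closed subset of $I_\lambda$ which does not contain $0$. By Claim \ref{analytic}, this subset is discrete.

At any other $s$, the path $X_Y$ is smooth by the implicit function theorem. Differentiating $G(X_Y(s)+isv)=Y$, we see that the non-zero vector $X_Y'(s)+iv$ lies in $\Lambda(X_Y(s),is)$. Lemma \ref{positive} and (\ref{eqherm}) give $\omega(X_Y'(s),v)>0$. By (\ref{eqlength}), the derivative $l_Y'(s)=\kappa\,\omega(v,X_Y'(s))$ is thus non-zero and has the sign of $-\kappa$. Since $l_Y$ is continuous, it is strictly monotone on $I_\lambda$. For $s>0$, inequality (\ref{eqext}) applied to $s\lambda$ reads $l_Y(s)\geq s\Ext_Y(\lambda)$. So $l_Y$ is increasing and unbounded.

If $\lambda$ has no closed leaf, then $I_\lambda=\R$, and (\ref{eqbridge}) gives $l_Y(s)\leq K/|s|$ for $s<0$. If $\lambda$ is a curve with weight $w$, Lemma \ref{wedge} gives $l_Y(s)\leq(1-|s|w/\pi)\,\ell_Y(\lambda)$ for $s<0$. In both cases $l_Y$ tends to $0$ at the lower end of $I_\lambda$.
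\end{proof}

\section{The injectivity of $\eq_{X,\lambda}$}

Theorem 2 is now immediate. An expression $Y=\gr_{s\lambda}X$ with $\ell_X(\lambda)=l$ is the same thing as a solution of $l_Y(s)=l$, and $l_Y(0)=\ell_Y(\lambda)$. So the assertions on uniqueness and existence follow from Proposition \ref{monotone}. Moreover $Y$ lies in $\eq_{X_0,\lambda}(\hat D(X_0,\lambda))$ exactly when it can be written $\gr_{s\lambda}X$ with $X$ on the earthquake path through $X_0$. This gives the partition.

Theorem 1 is contained in the next proposition, since the component $D(X,\lambda)$ is closed in $\hat D(X,\lambda)$.

\begin{prop}\label{final}
The holomorphic map $\eq_{X,\lambda}:\hat D(X,\lambda)\to\T$ is injective and proper, and its derivative does not vanish on $D(X,\lambda)$.
\end{prop}

\begin{proof}
Assume that $a+ib$ and $a'+ib'$ have the same image $Y$. Then $X_Y(b)=X+av$ and $X_Y(b')=X+a'v$. By (\ref{eqlength}) we have $l_Y(b)=\ell_X(\lambda)=l_Y(b')$. Proposition \ref{monotone} yields $b=b'$. Hence $X+av=X+a'v$, and $a=a'$.

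\begin{claim}\label{proper}
The map $\eq_{X,\lambda}$ is proper on $\hat D(X,\lambda)$.
\end{claim}

\begin{proof}
Assume that $Y_k=\eq_{X,\lambda}(a_k+ib_k)$ converges to $Y\in\T$. The earthquake along $\lambda$ preserves the length of $\lambda$ and the lengths of its closed leaves. When $b_k>0$, inequality (\ref{eqext}) gives $b_k\Ext_{Y_k}(\lambda)\leq\ell_X(\lambda)$. When $b_k<0$, inequality (\ref{eqbridge}) gives $|b_k|\,\ell_X(\lambda)\leq K$; if moreover $\gamma$ is a closed leaf of $\lambda$ with the maximal weight $w$, Lemma \ref{wedge} gives $1-|b_k|w/\pi\geq\ell_X(\gamma)/\ell_{Y_k}(\gamma)$. So a subsequence of $(b_k)$ converges to some $b\in I_\lambda$. Along this subsequence $X+a_kv=X_{Y_k}(b_k)$ tends to $X_Y(b)$. Therefore $a_k$ converges to some $a$ with $X+av=X_Y(b)$, and $a+ib$ lies in $\hat D(X,\lambda)$.
\end{proof}

\begin{claim}\label{immersion}
For $t\in D(X,\lambda)$, the differential $d_XE_t$ is invertible.
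\end{claim}

\begin{proof}
Put $\Lambda_0=\Lambda(X,0)$. The decomposition $V_\C=\Lambda_0\oplus\overline\Lambda_0$ is $H$-orthogonal. The form $H$ is positive definite on $\Lambda_0$ and $-H$ is positive definite on $\overline\Lambda_0$; we use the corresponding norms. By Lemma \ref{positive}, $H$ is non-negative on $\Lambda(X,t)$. So $\Lambda(X,t)$ is the graph of a linear map $B(t):\Lambda_0\to\overline\Lambda_0$ with $\|B(t)\|\leq1$. This map depends holomorphically on $t$, and $B(0)=0$. Since $D(X,\lambda)$ is connected, the maximum principle gives $\|B(t)\|<1$ on $D(X,\lambda)$. Thus $H$ is positive definite on $\Lambda(X,t)$, and $d_XE_t$ is injective by (\ref{eqkernel}).
\end{proof}

By Lemma \ref{local}, the derivative of $\eq_{X,\lambda}$ at $t$ is $d_XE_t(v)$. Since $v\neq0$, Claim \ref{immersion} shows that it does not vanish on $D(X,\lambda)$. This completes the proof of Proposition \ref{final}, and with it that of Theorem 1.
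\end{proof}

\begin{thebibliography}{99}

\bibitem{bers} L. Bers, {\em On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970).

\bibitem{currents} F. Bonahon, {\em The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem{shear} F. Bonahon, {\em Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. 5 (1996).

\bibitem{bo} F. Bonahon and J.-P. Otal, {\em Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 160 (2004).

\bibitem{bh} A. Borel and A. Haefliger, {\em La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).

\bibitem{bridgeman} M. Bridgeman, {\em Average bending of convex pleated planes in hyperbolic three-space}, Invent. Math. 132 (1998).

\bibitem{brom} K. Bromberg, {\em Rigidity of geometrically finite hyperbolic cone-manifolds}, Geom. Dedicata 105 (2004).

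\bibitem{cs} Y.-E. Choi and C. Series, {\em Lengths are coordinates for convex structures}, J. Differential Geom. 73 (2006).

\bibitem{cdp} M. Coornaert, T. Delzant and A. Papadopoulos, {\em G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{dular} B. Dular, {\em Bending parameterization of geometrically finite hyperbolic manifolds}, arXiv:2609.29450.

\bibitem{ds} B. Dular and J.-M. Schlenker, {\em Convex co-compact hyperbolic manifolds are determined by their pleating lamination}, arXiv:2403.10090.

\bibitem{dumas} D. Dumas, {\em Complex projective structures}, in Handbook of Teichm\"uller theory II, EMS, 2009.

\bibitem{dw} D. Dumas and M. Wolf, {\em Projective structures, grafting and measured laminations}, Geom. Topol. 12 (2008).

\bibitem{em} D. B. A. Epstein and A. Marden, {\em Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, in London Math. Soc. Lecture Note Ser. 111, 1987.

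\bibitem{goldman} W. Goldman, {\em The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem{gupta} S. Gupta, {\em On the asymptotic behavior of complex earthquakes and Teichm\"uller disks}, arXiv:1311.4933.

\bibitem{hk} C. Hodgson and S. Kerckhoff, {\em Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998).

\bibitem{kt} Y. Kamishima and S. P. Tan, {\em Deformation spaces on geometric structures}, in Adv. Stud. Pure Math. 20, 1992.

\bibitem{kawai} S. Kawai, {\em The symplectic nature of the space of projective connections on Riemann surfaces}, Math. Ann. 305 (1996).

\bibitem{ks} L. Keen and C. Series, {\em Pleating invariants for punctured torus groups}, Topology 43 (2004).

\bibitem{ker} S. Kerckhoff, {\em The Nielsen realization problem}, Ann. of Math. 117 (1983).

\bibitem{plissage} C. Lecuire, {\em Plissage des vari\'et\'es hyperboliques de dimension 3}, Invent. Math. 164 (2006).

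\bibitem{continuity} C. Lecuire, {\em Continuity of the bending map}, arXiv:math/0411412.

\bibitem{loj} S. {\L}ojasiewicz, {\em Triangulation of semi-analytic sets}, Ann. Scuola Norm. Sup. Pisa 18 (1964).

\bibitem{loustau} B. Loustau, {\em The complex symplectic geometry of the deformation space of complex projective structures}, Geom. Topol. 19 (2015).

\bibitem{mc} C. McMullen, {\em Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. 11 (1998).

\bibitem{sw} K. Scannell and M. Wolf, {\em The grafting map of Teichm\"uller space}, J. Amer. Math. Soc. 15 (2002).

\bibitem{sb} Y. S\"ozen and F. Bonahon, {\em The Weil--Petersson and Thurston symplectic forms}, Duke Math. J. 108 (2001).

\bibitem{sullivan} D. Sullivan, {\em Combinatorial invariants of analytic spaces}, in Lecture Notes in Math. 192, Springer, 1971.

\bibitem{tanigawa} H. Tanigawa, {\em Grafting, harmonic maps and projective structures on surfaces}, J. Differential Geom. 47 (1997).

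\end{thebibliography}

\end{document}
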